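\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Finite presentation of pro-$p$ branch groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\ev}{\mathop{\rm ev}\nolimits}
\newcommand{\cores}{\mathop{\rm cor}\nolimits}
\newcommand{\st}{\mathop{\rm St}\nolimits}
\newcommand{\rs}{\mathop{\rm RiSt}\nolimits}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\newcommand{\D}{\mathcal{D}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}
\maketitle

\begin{abstract}
For every odd prime $p$ we construct a finitely presented just-infinite pro-$p$ branch group. It is
a self-similar group of finite type, and all of its second cohomology comes from the Frattini
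quotient. As a corollary, its congruence quotients have pro-$p$ presentations of bounded size.
\end{abstract}

\section{\large Introduction}

Let $X$ be a finite alphabet and let $\mathcal P$ be a group of automorphisms of the first $D$
levels of the rooted tree $X^*$. The automorphisms of $X^*$ that act as an element of $\mathcal P$
on the first $D$ levels below every vertex form a profinite group, the \textit{self-similar group of
finite type} with pattern $\mathcal P$ \cite[Section~7]{solved}. If it is transitive on the levels,
it is a branch group. We show that such a group can be a finitely presented pro-$p$ group.

\begin{thm}\label{thm_main}
For every odd prime $p$ there exists a just-infinite pro-$p$ branch group $G$ which is finitely
presented as a pro-$p$ group. Moreover, $G$ is a self-similar group of finite type over an alphabet
of size $p^n$, it is regular branch over its Frattini subgroup $\Phi(G)$, and the inflation
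$H^2(G/\Phi(G),\F)\to H^2(G,\F)$ is surjective.
\end{thm}

A transitive pattern of depth one gives an infinite wreath power $\ldots\wr H\wr H$.
I.~Bondarenko \cite{bond} proved that this group is finitely generated exactly when $H$ is perfect,
so pro-$p$ examples need deeper patterns. Finite generation of general iterated wreath products was
characterized by E.~Detomi and A.~Lucchini \cite{dl}. A criterion for level-transitive groups of
finite type was given by I.~Bondarenko and I.~Samoilovych \cite{bs}.

The earlier results on relations point in the opposite direction to Theorem~\ref{thm_main}.
L.~Bartholdi \cite{bartholdi} proved that a large class of contracting regular branch groups are not
finitely presented, and the survey \cite{bgs} suggests that branch groups probably never are.
M.~Benli \cite{benli} proved that the pro-$2$ completion of the Grigorchuk group is not finitely
presented. M.~Vannacci \cite{vannacci} proved the same for iterated wreath products of simple groups
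when a fixed prime divides infinitely many of their Schur multipliers. That obstruction disappears
for perfect groups with trivial multiplier, but this remedy is not available for pro-$p$ groups. To
our knowledge, no finitely presented pro-$p$ branch group was known.

Our group is determined by an elementary abelian group $Q$ and a subgroup $P\leq Q\wr\F^n$ with
Frattini quotient $Q$. We arrange that the relations of $P$ which are not seen in $Q$ fail in $G$,
because their sections are exactly the normal generators of $\Phi(G)$. The main work is to show that
no other relations appear. This is a question about third cohomology, as in the 1-2-3 theorem on
fibre products \cite{bbms}. We use two classical ideas. One is G.~Baumslag's \cite{baumslag}: a second
commuting operator makes many commutation relations follow from a few. The other is due to
B.\,H.~Neumann and H.~Neumann \cite{nn}: generators are placed at points with distinct differences,
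so that commutators isolate one coordinate.

\section{\large Automorphisms of a rooted tree and relative cohomology}

For a group $G$ of automorphisms of $X^*$, let $\st_G(j)$ be the stabilizer of the $j$-th level. Let
$\rs_G(j)$ be the product, over the vertices $v$ of this level, of the subgroups acting only below
$v$. A level-transitive group is \textit{branch} if every $\rs_G(j)$ has finite index. A self-similar
level-transitive group is \textit{regular branch} over a normal subgroup $K$ of finite index if
$K^X\leq K$, where the factor $K_x$ acts below $x$.

Let $V=\F^n$ act on the alphabet $X=\F^n$ by translations. Suppose we are given an elementary abelian
$p$-group $Q$, a submodule $M\leq Q^X$ which projects onto each coordinate, and an epimorphism $\rho$
from $P=M\rtimes V\leq Q\wr V$ onto $Q$. For a group $\Gamma$ with an epimorphism onto $Q$, let
$\Gamma^+$ be the preimage of $P$ in $\Gamma\wr V$. It maps onto $P$, and hence onto $Q$. Put
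\begin{equation}\label{eq_G}
G_0=Q,\qquad G_{j+1}=G_j^+,\qquad G=\lim_{\longleftarrow}G_j,
\end{equation}
where the maps $G_{j+1}\to G_j$ are induced by $\rho:G_1=P\to Q$. Then $G$ is a pro-$p$ group and
$G=G^+\leq G\wr V$. This recursion defines a level-transitive action of $G$ on $X^*$. If $K$ is the
kernel of $G\to Q$, then $K^{X^j}$ is the kernel of $G\to G_j$. So if the action is faithful, $G$ is
regular branch over $K$.

Cohomology has coefficients in $\F$ unless stated otherwise. The minimal numbers of generators and
relations of a pro-$p$ group are the dimensions of $H^1$ and $H^2$ \cite[I.4]{serre}. We use standard
facts on corestriction and the Hochschild--Serre spectral sequence \cite{evens}.

For an epimorphism of finite groups $\Gamma\to Q$ with kernel $K$, let $H^*(Q,\Gamma)$ be the relative
cohomology of the map of classifying spaces. There is an exact sequence
\[
\ldots\to H^{i-1}(\Gamma)\to H^i(Q,\Gamma)\to H^i(Q)\to H^i(\Gamma)\to\ldots,
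\]
and there is the usual exact sequence of a triple. The relative groups are computed by the spectral
sequence of the extension with its bottom row removed. They vanish for $i\leq1$, we have
$H^2(Q,\Gamma)=\Hom(K,\F)^\Gamma$, and the sequence
\begin{equation}\label{eq_rel}
0\to H^1(Q;H^1(K))\to H^3(Q,\Gamma)\to H^2(K)^Q\to H^2(Q;H^1(K))
\end{equation}
is exact.

From now on $p$ is odd. For an elementary abelian group $E$ there are natural decompositions
\[
H^2(E)=\Lambda^2E^*\oplus\beta E^*,\qquad H^3(E)=\Lambda^3E^*\oplus E^*\cdot\beta E^*,
\]
where $\beta$ is the Bockstein map. So a class in $H^3(E)$ has an \textit{alternating part}, which is
an alternating trilinear form, and a \textit{bilinear part}, obtained by writing $\mu\otimes\mu'$ for
$\mu\cdot\beta\mu'$. The Bockstein of an alternating bilinear form is an antisymmetric bilinear part.

\section{\large Construction of the pattern}

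Fix $n$ sufficiently large in terms of $p$, and a basis $v_1,\ldots,v_n$ of $V$. Write $\tau_x$ for the
action of $x\in V$ on a module; on functions, $(\tau_xf)(y)=f(x+y)$. Put $\partial_i=\tau_{v_i}-1$, so
that $\F[V]=\F[\partial_1,\ldots,\partial_n]/(\partial_i^p)$, and let $J$ be the augmentation ideal.
Let $\delta_x$ be the indicator function of $x$, and let $I$ be the module of functions $X\to\F$ with
zero sum. For $g\in I$ put $g*m=\sum_xg(x)\tau_xm$.

\medskip\noindent\textbf{The module $M$.}
Let $A$ be the module of affine functions $X\to\F$. It is presented by the coordinate functions
$x_1,\ldots,x_n$ with the relations $\partial_jx_i=0$ for $j\neq i$ and $\partial_ix_i=\partial_1x_1$
for $i>1$. Let $L$ be the module with generators $e_1,\ldots,e_n$ and relations
$\partial_je_i=\partial_ie_j$ for $i<j$. The map $e_i\mapsto\partial_i\delta_0$ sends $L$ onto $I$. Its
kernel is the first Koszul homology of $\F[V]$, which has the basis of invariant vectors
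$\partial_i^{p-1}e_i$.

Take copies $L_1,\ldots,L_n$ of $L$, with generators $e_{l,i}$, and $n^2$ copies $A_{l,i}$ of $A$. Let
$M_0$ be their direct sum with $\partial_i^{p-1}e_{l,i}$ identified with the constant $1\in A_{l,i}$.
Let $U_0$ be the span of these $n^2$ constants. Let $M_1=A\otimes U$ be the module of affine maps from
$X$ to a vector space $U$, whose dimension will be fixed below. We regard $U\leq M_1$ as the constant
maps. Put
\[
M=M_0\oplus M_1,\qquad P=M\rtimes V,\qquad P_0=M_0\rtimes V.
\]
There is an epimorphism $\pi:M\to V\otimes I$, $e_{l,i}\mapsto v_l\otimes\partial_i\delta_0$. Its kernel
$M_a$ is the direct sum of $M_1$ and the $A_{l,i}$.

We have $W=M/JM=W_L\oplus W_0\oplus W_1$. Here $W_L$ has the basis $e_{l,i}$, the space $W_0$ comes from
the $A_{l,i}$, and $W_1=\Hom(V,U)$ consists of the linear parts of the maps in $M_1$. Let
\[
\rho:P\to Q=V\oplus W=\Sigma\oplus W_1,\qquad \Sigma=V\oplus W_L\oplus W_0,
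\]
be the Frattini quotient. The duals of these summands are regarded as subspaces of $Q^*$.

The commutator in $P$ induces an alternating map $\br{\cdot}{\cdot}$ from $Q\times Q$ to $Z=JM/J^2M$.
We have $Z=Z_0\oplus U$, where $Z_0$ is the sum of $n$ copies of the symmetric square of $V$. The
bracket vanishes on $V\times V$, $W\times W$ and $V\times W_0$. The element
\[
\br{v_j}{e_{l,i}}=\br{v_i}{e_{l,j}}
\]
is the monomial $v_iv_j$ in the $l$-th copy, and $\br v\lambda=\lambda(v)$ for $\lambda\in W_1$. Note
that the $Z_0$-component of a bracket depends only on the $\Sigma$-components of its arguments. The
group $P/J^2M$ has exponent $p$. Hence $H^2(Q,P)=Z^*$, and this space embeds in $H^2(Q)$ as the forms
$\zeta\br{\cdot}{\cdot}$.

Let $Y$ be the kernel of the map of coinvariants $(\Lambda^2M)_V\to\Lambda^2W$. It is spanned by the
classes $m\wedge r$ with $r\in JM$. Define $\Psi:(\Lambda^2M)_V\to V\otimes M$ by
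\[
\Psi(m\wedge m')=\sum_x\bigl((\pi m)(x)\otimes\tau_xm'-(\pi m')(x)\otimes\tau_xm\bigr).
\]

\begin{lem}\label{lem_module}
\begin{enumerate}
\item[(a)] The map $H_1(V;M)\to H_1(V;W)=V\otimes W$ is injective, with cokernel $Z$.
\item[(b)] The image of $M_a\wedge M$ in $(\Lambda^2M)_V$ meets $Y$ trivially. In particular, $Y$ is
spanned by classes from $\Lambda^2M_0$ and does not depend on $U$.
\item[(c)] The map $\Psi$ is injective on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The space $H_1(V;M)$ is spanned by the defining relations of $M$, and the map takes a relation to
its linear part in the $\partial_i$. These linear parts are independent: the relation that identifies
$\partial_i^{p-1}e_{l,i}$ with $1\in A_{l,i}$ has linear part $\pm\partial_1x_1$ in that copy of $A$. The
cokernel is $(JM)_V=Z$.

(b) We claim that $1\otimes m$ vanishes in $(A\otimes M)_V$. It suffices to check this for the
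generators $m$. If $m$ is a generator $x_k$ of a copy of $A$ and $i\neq k$, then
$1\otimes m=\partial_i(x_i\otimes m)$. If $m=e_k$ and $i\neq k$, then
\[
1\otimes\tau_{v_i}e_k=\partial_i(x_i\otimes e_k)-\partial_k(x_i\otimes e_i).
\]
This proves the claim, so $(M_a\otimes M)_V=(W_0\oplus W_1)\otimes W$. Therefore the image of
$M_a\wedge M$ is a quotient of $(W_0\oplus W_1)\wedge W$, and it embeds in $\Lambda^2W$.

(c) The homology sequence of $0\to I\otimes M\to\F^X\otimes M\to M\to0$ shows that the kernel of
$(I\otimes M)_V\to M$, $g\otimes m\mapsto g*m$, is $H_1(V;M)$. By (a), this kernel embeds in
$(I\otimes W)_V=V\otimes W$. Let $y\in Y$, and let $y'\in(V\otimes I\otimes M)_V$ be its image under
$m\wedge m'\mapsto\pi m\otimes m'-\pi m'\otimes m$. The image of $y'$ in $(V\otimes I\otimes W)_V$ is
zero, so $\Psi(y)=0$ implies $y'=0$. Since $p$ is odd, the exterior square of $V\otimes I$ is a direct
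summand of its tensor square. Hence $y$ vanishes in $(\Lambda^2(M/M_a))_V$, and $y=0$ by (b).
\end{proof}

Projecting the elements $\Psi(L_1\wedge JL_2)$ to $v_1\otimes v_2\otimes I$ gives
$\dim Y\geq\dim J^2I=p^n-O(n^2)$. We now fix
\[
k=\dim U=\dim Y-\dim Z_0\geq n^2
\]
and a basis $u_1,\ldots,u_k$ of $U$.

\medskip\noindent\textbf{The embedding $M\leq Q^X$.}
We shall define a linear map $\ev:M\to Q$ and regard $m\in M$ as the function $m(x)=\ev(\tau_xm)$.

We start with the $\Sigma$-component on $M_0$. Fix a basis of $\Sigma$ consisting of the $v_l$, the
$e_{l,i}$ and a basis of $W_0$. For a basis vector $\sigma$, put $l(\sigma)=l$ if $\sigma=v_l$, and
$l(\sigma)=n$ otherwise. Choose disjoint sets $R_\sigma\subset X$ of size $64$ such that any six
elements of their union $R$ are linearly independent. A greedy choice works, because $|R|=O(n^3)$.
The operator $\sum_{s\in R_{v_l}}\tau_s$ is invertible, since $p\nmid64$. So for $m\in M$ there are
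unique $g_l\in I$ such that
\[
(\pi m)(x)=\sum_l\sum_{s\in R_{v_l}}g_l(x+s)v_l.
\]
For $m\in M_0$ put
\[
\ev(m)=\sum_\sigma\sum_{s\in R_\sigma}g_{l(\sigma)}(s)\,\sigma+\kappa(m),
\]
where the linear map $\kappa:M_0\to W_1$ will be chosen below. Thus the $V$-component of $m(x)$ is
$(\pi m)(x)$. For $l<n$, the elements of $L_l$ take values in $\F v_l+W_1$.

Next we define $\ev$ on $M_1$. Let $T_1,\ldots,T_6$ be the operators on $U$ indexed by a parity and a
shift $t\in\{0,1,-1\}$. Such an operator sends $u_i$ to $u_{i+t}$ if $i$ has the given parity and
$1\leq i+t\leq k$, and to zero otherwise. Let $T_1$ be the one with odd parity and shift $0$. Put
$T_l=0$ for $l>6$, and define an injective map $T:U\to W_1$ by $(Tu)(v_l)=T_lu$. The following
properties are immediate.
\begin{enumerate}
\item[(T1)] For each basis vector $u$, the images of the operators $T_l$ with $T_lu=0$ span $U$.
\item[(T2)] For each $i$, the vectors $T_lu$, where $u$ is a basis vector with $T_iu=0$, span $U$.
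\item[(T3)] The only subspaces invariant under all $T_l$ are $0$ and $U$.
\end{enumerate}
For $\lambda\in W_1$ let $\varepsilon(\lambda)$ be the coefficient of $u_1$ in $\lambda(v_1)$, so that
$\varepsilon(Tu_1)=1$. For an affine map $h\in M_1$ with linear part $\lambda$ and constant term $u$ put
\[
\ev(h)=\lambda+\varepsilon(\lambda)e_{1,1}+Tu.
\]
The submodule $M_1^\circ\leq M_1$ defined by $\varepsilon(\lambda)=0$ satisfies $\ev(M_1^\circ)=W_1$.

The \textit{support} of $m\in JM$ is the set of $x$ for which $m(x)$ has a non-zero $\Sigma$-component.
The \textit{size} of $m$ is the number of pairs $(l,y)$ with $g_l(y)\neq0$. The support lies in the
union of the corresponding sets $y-R$. The module $JM$ is spanned by elements of size at most $4$,
because $JI$ is spanned by second differences. For a basis vector $\sigma$, a
\textit{$\sigma$-element} is an element of $JL_{l(\sigma)}$ of size at most $4$ whose value at $0$ has
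$\Sigma$-component $\sigma$. None of these notions depends on $\kappa$.

\begin{lem}\label{lem_local}
Let $r\in JM$ have size at most $20$, and let $\sigma\neq\sigma'$ be basis vectors of $\Sigma$. There
are a $\sigma$-element $m$ and a $\sigma'$-element $m'$ such that no point $x\neq0$ lies in the supports
of two of the elements $r,m,m'$.
\end{lem}

\begin{proof}
For distinct $y,s\in R$, the sets $y-R$ and $s-R$ meet only in $0$. If $y\notin R$ and $y-R$ meets
$s-R$, then $s$ occurs in an expression of $y$ as a linear combination of at most three elements of
$R$. Such an expression is unique, so there are at most three such $s\in R$. Hence we can choose
$s\in R_\sigma$ and $s'\in R_{\sigma'}$ such that $s-R$, $s'-R$ and the support of $r$ pairwise meet at
most in $0$.

Take $m\in JL_{l(\sigma)}$ with $g_{l(\sigma)}=\delta_s-\delta_{s+a}-\delta_{s+b}+\delta_{s+a+b}$. Here we
choose $a$, and then $b$, so that $s+a-R$, $s+b-R$ and $s+a+b-R$ avoid the three sets above. Only
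$O(|R|^2)$ values are excluded at each choice. Construct $m'$ in the same way, avoiding also the
translates used for $m$.
\end{proof}

It remains to choose $\kappa$. The $V$-invariant alternating map
\[
\nu(m,m')=\sum_x\br{m(x)}{m'(x)}
\]
is the composition of $\Psi$ with $v\otimes m\mapsto\br v{\ev m}$. For $m,m'$ as in
Lemma~\ref{lem_local} we have
\begin{equation}\label{eq_local}
\nu(m,m')\equiv\br\sigma{\sigma'}\pmod U.
\end{equation}
So the $Z_0$-component of $\nu$, which does not depend on $\kappa$, maps $Y$ onto $Z_0$. Its kernel
$Y_1\leq Y$ has dimension $k$.

To give $\kappa$ is the same as to give the linear map $V\otimes M_0\to U$,
$v\otimes m\mapsto\kappa(m)(v)$. The subspaces $\Psi(Y_1)$ and $v_7\otimes U_0$ of $V\otimes M_0$ have
dimension at most $k$. We choose this map to be injective on each of them. By
Lemma~\ref{lem_module}(c),
\begin{equation}\label{eq_iso}
\nu:Y\to Z\quad\mbox{is an isomorphism.}
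\end{equation}

\begin{lem}\label{lem_faithful}
The map $\ev$ is surjective, the resulting map $M\to Q^X$ is injective, and the group $G$ defined by
(\ref{eq_G}) acts faithfully on $X^*$.
\end{lem}

\begin{proof}
Surjectivity follows from the existence of $\sigma$-elements and from $\ev(M_1^\circ)=W_1$. The
invariant vectors of $M_a$ form the space $U_0\oplus U$. It is mapped injectively into $W_1$, by the
choice of $\kappa$ and because $T_7=0$. The kernel of $M\to Q^X$ is a submodule of $M_a$ without
non-zero invariant vectors, so it is zero.

Let $F\leq Q$ be the image of the kernel of the action, and let $M_F$ be the submodule of the $m\in M$
with all values in $F$. An element of the kernel fixes the first level, and its sections lie in the
kernel. So $F$ lies in the image of $M_F$ in $W$. It follows that $M_F\leq M_a$ and
$F\leq W_0\oplus W_1$.

Put $U_F=M_F\cap U$. Any $\lambda\in F\cap W_1$ is the linear part of an element
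$m\in M_F\cap(M_1+U_0)$. Then $\lambda(v)=(\tau_v-1)m\in U_F$ for all $v$. Also
$\varepsilon(\lambda)=0$, since $m(0)$ has no $W_L$-component. Applying this to $\lambda=Tu$ for
$u\in U_F$, we see that $U_F$ is invariant under all $T_l$ and does not contain $u_1$. By (T3),
$U_F=0$, and so $F\cap W_1=0$. Therefore $M_F$ has no non-zero invariant vectors, and $F=0$.

Thus the kernel of the action lies in $K$. Being closed under sections, it lies in every $K^{X^j}$,
so it is trivial.
\end{proof}

\section{\large Norms of cohomology classes}

For $c\in H^*(M)$, let $\cores c\in H^*(P)$ be its corestriction. The restriction of $\cores c$ to $M$
is the \textit{norm} $Nc=\sum_x\tau_x^*c$. We call a class in $H^*(M)$ \textit{top} if it is inflated
from $W$. For a multilinear form, this means that it vanishes whenever one argument lies in $JM$.
Every class in $\rho^*H^*(Q)$ restricts to a top class.

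\begin{lem}\label{lem_H2}
If $\zeta\in Z^*$ and $N\ev^*\zeta$ is top, then $\zeta=0$. Moreover,
$H^2(P)=\rho^*H^2(Q)+\cores\ev^*Z^*$.
\end{lem}

\begin{proof}
We have $N\ev^*\zeta=\zeta\nu$, so the first claim follows from (\ref{eq_iso}). By (\ref{eq_iso}) again,
every invariant alternating bilinear form on $M$ is the sum of a top form and some $\zeta\nu$. Invariant
classes in $\beta M^*$ are top. It remains to consider classes that vanish on $M$. By
Lemma~\ref{lem_module}(a), the map $V^*\otimes W^*\to H^1(V;M^*)$ is surjective. So, modulo
$\rho^*H^2(Q)$, such a class is inflated from $V$.
\end{proof}

For a bilinear map $\varphi:M\times Z\to\F$ define the alternating form
\[
\hat\varphi(m,m',m'')=\varphi(m,\br{m'(0)}{m''(0)})+\varphi(m',\br{m''(0)}{m(0)})
+\varphi(m'',\br{m(0)}{m'(0)}).
\]
These forms make up the subspace $M^*\cdot\ev^*Z^*$ of $H^3(M)$. The letter $\chi$ will always denote
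such a bilinear map that factors through $W\times Z$. For it,
\[
N\hat\chi(m,m',m'')=\chi(m,\nu(m',m''))+\chi(m',\nu(m'',m))+\chi(m'',\nu(m,m')).
\]

\begin{lem}\label{lem_chi}
Suppose that $N\hat\chi$ is top. Then $\chi$ vanishes on $(W_0\oplus W_1)\times Z$. If, in addition,
$N\hat\chi$ vanishes on $W_L\times W_L\times T(U)$, then $\chi=0$.
\end{lem}

\begin{proof}
Let $h\in M_a$, $m\in M$ and $r\in JM$. By Lemma~\ref{lem_module}(b), $\nu(r,h)=0$. So
$0=N\hat\chi(h,m,r)=\chi(h,\nu(m,r))$, and the first claim follows from (\ref{eq_iso}).

If $h\in M_1$ has linear part $Tu$, then $\nu(e_{l,i},h)=-T_lT_iu$. The additional assumption therefore
gives
\[
\chi(e_{l,i},T_{l'}T_ju)=\chi(e_{l',j},T_lT_iu).
\]
Take a basis vector $u$ with $T_iu=0$, and $j$ with $T_ju=u$. By (T2) we get $\chi(e_{l,i},U)=0$.
Finally, let $m,m'\in JM$ be as in (\ref{eq_local}). Then
$0=N\hat\chi(e_{l,i},m,m')=\chi(e_{l,i},\br\sigma{\sigma'})$, so $\chi=0$.
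\end{proof}

The following subspace will turn out to contain all classes of $H^3(Q)$ that vanish in $G$:
\[
\D=\{c\in H^3(Q):\ \rho^*c=\cores\hat\chi\mbox{ for some }\chi\}.
\]

\begin{lem}\label{lem_D}
Let $c\in H^3(Q)$ and $\rho^*c=\cores\hat\chi$.
\begin{enumerate}
\item[(a)] If $\chi=0$, then $c\in H^3(\Sigma)+Q^*\cdot Z^*+\beta Z^*$, and the bilinear part of $c$ lies
in $\beta Z^*+(W_L\oplus W_0)^*\cdot\beta V^*$.
\item[(b)] In general, $c\in\theta+H^3(\Sigma)+Q^*\cdot Z^*+\beta Z^*$, where
$\theta\in\Lambda^2W_L^*\wedge W_1^*$ agrees with $N\hat\chi$ on $W_L\times W_L\times W_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The subgroup $U$ is central in $P$, and $P/U=P_0\times W_1$. In the spectral sequence of this
extension, the transgression maps $H^1(U)$ isomorphically onto the image of $U^*\leq Z^*\leq H^2(Q)$.
Hence $d_2$ is injective on $\Lambda^2H^1(U)$. Since the transgression commutes with $\beta$ up to sign,
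the kernel of $H^3(P/U)\to H^3(P)$ is the image of $Q^*\cdot U^*+\beta U^*$. By the K\"unneth formula,
the kernel of $H^3(Q)\to H^3(P/U)$ is $W_1^*\cdot Z_0^*+\mathcal K$, where $\mathcal K$ is the kernel of
$H^3(\Sigma)\to H^3(P_0)$. Thus
\[
c\in\mathcal K+Q^*\cdot Z^*+\beta Z^*.
\]

Restricting to $M_0$ and to $V$ shows that a class in $\mathcal K$ has no components in
$H^3(W_L\oplus W_0)$ and $H^3(V)$. Its component in $V^*\cdot\beta(W_L\oplus W_0)^*$ then has zero image
in $H^1(V;M_0^*)$, which is a summand of the term $E_2^{1,2}$ for $P_0=M_0\rtimes V$. By
Lemma~\ref{lem_module}(a), this component corresponds to an element of $Z_0^*$, so it can be removed by
subtracting an element of $\beta Z_0^*$. The remaining bilinear part lies in
$(W_L\oplus W_0)^*\cdot\beta V^*$.

(b) Let $\zeta\in Z^*$. The form $\zeta\nu$ vanishes on $M_a\times M_a$, and on $JM\times M_1$ by
Lemma~\ref{lem_module}(b). So it is the sum of a form inflated from $M_0$ and a form
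$\omega_\zeta\in W_L^*\wedge W_1^*$.

We claim that $\cores\ev^*\zeta-\rho^*\omega_\zeta$ is inflated from the retract $P_0$. Subtract from it
the inflation of its restriction to $P_0$. The resulting class vanishes on $M$ and on $V$, and it is
fixed by the automorphism of $P$ which is $-1$ on $M$ and the identity on $V$. This automorphism acts
as $-1$ on $H^1(V;M^*)$. So the class is inflated from $V$, and hence is zero.

The norm $N\hat\chi$ is top. By Lemma~\ref{lem_chi}, $\chi=\sum\chi_\zeta\otimes\zeta$ with
$\chi_\zeta\in W_L^*$, where $\zeta$ runs over a basis of $Z^*$. The projection formula gives
$\cores\hat\chi=\sum\rho^*\chi_\zeta\cdot\cores\ev^*\zeta$. Put $\theta=\sum\chi_\zeta\wedge\omega_\zeta$.
This form agrees with $N\hat\chi$ on $W_L\times W_L\times W_1$, and $\rho^*(c-\theta)$ is inflated from
$P_0$. Therefore $c-\theta$ differs from its restriction to $\Sigma$ by an element of $\ker\rho^*$, and
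we apply (a).
\end{proof}

\begin{prop}\label{prop_norm}
Let $\tilde c=\ev^*c+\hat\varphi$, where $c\in\D$. If $N\tilde c$ is top, then $\tilde c=\hat\chi$ for
some $\chi$.
\end{prop}

\begin{proof}
The alternating and bilinear parts of $\tilde c$ both have top norms. By Lemma~\ref{lem_D}(b), after
changing $\varphi$, the alternating part is
\[
a=\hat\varphi+\ev^*\theta_0+\ev^*\theta,\qquad\theta_0\in\Lambda^3\Sigma^*,\quad
\theta\in\Lambda^2W_L^*\wedge W_1^*.
\]
An element $u\in U\leq JM$ is invariant and has the constant value $Tu\in W_1$. Suppose that each of
$m,m'$ lies in $M_a$ or in one of the $L_l$. Then
\begin{align}
0=Na(m,m',u)={}&\sum_x\varphi(\tau_xm,\br{m'(x)}{Tu})-\sum_x\varphi(\tau_xm',\br{m(x)}{Tu})\notag\\
&+\varphi(u,\nu(m,m'))+\sum_x\theta(m(x),m'(x),Tu).\label{eq_main}
\end{align}
The last sum depends only on the $W_L$-components of $m(x)$ and $m'(x)$.

Take $l\leq6$ and $m\in L_l$ with $\pi m=v_l\otimes g$. Take $m'\in M_a$, or $m'\in L_j$ with $T_ju=0$.
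The first and last sums in (\ref{eq_main}) vanish, and with $r=g*m'$ we get
\begin{equation}\label{eq_r}
\varphi(r,T_lu)=\varphi(u,\nu(m,m')),\qquad\nu(m,m')\equiv\br{v_l}{r(0)}\pmod U.
\end{equation}
The congruence is an equality if $m'\in M_a$.

\textit{Step 1: $\varphi(U,U)=0$.} For $m'\in M_1$, the element $r=u'$ is an arbitrary element of $U$,
and (\ref{eq_r}) reads $\varphi(u',T_lu)=\varphi(u,T_lu')$. Fix a basis vector $u$ and apply (T1).

\textit{Step 2: $\theta=0$ and $c\in\ker\rho^*$.} Let each of $\sigma\neq\sigma'$ be either a basis
vector of $W_L$ or a vector $v_i$ with $T_iu=0$. Take $m,m'$ from Lemma~\ref{lem_local}. The first two
sums in (\ref{eq_main}) vanish, since $T_n=0$. By (\ref{eq_local}) and Step~1,
\[
\varphi(u,\br\sigma{\sigma'})+\theta(\sigma,\sigma',Tu)=0.
\]
Taking $\sigma,\sigma'\in W_L$ shows that $\theta$ vanishes on $W_L\times W_L\times T(U)$. Write
$\rho^*c=\cores\hat\chi_0$. Lemmas~\ref{lem_D}(b) and~\ref{lem_chi} give $\chi_0=0$, and so $\theta=0$.
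Taking $\sigma=v_i$ gives
\begin{equation}\label{eq_special}
\varphi(u,\br{v_i}{W_L})=0\quad\mbox{whenever }T_iu=0.
\end{equation}

\textit{Step 3: $\varphi(JM,U)=0$.} The module $JM$ is spanned by the elements $r$ of (\ref{eq_r}). If
$m'\in M_a$, or $m'\in L_j$ with $j<n$, then $\br{v_l}{r(0)}\in U$. So $\varphi(r,U)=0$ by Step~1 and
(T2).

For $r\in JL_n$, equation (\ref{eq_r}) and Step~1 give $\varphi(r,T_lu)=\varphi(u,\br{v_l}w)$ for all $u$
and $l\leq 6$, where $w$ is the $W_L$-component of $r(0)$. Using $\sigma$-elements and linearity, we may
assume that $w=0$ or $w=e_{j,i}$. In the second case $\br{v_l}w=\br{v_i}{e_{j,l}}$, so the right side
vanishes by (\ref{eq_special}) whenever $T_iu=0$. Again (T2) gives $\varphi(r,U)=0$.

\textit{Step 4: $a=\hat\chi$ for some $\chi$.} The $\Sigma$-component of $\ev$ maps $JM$ onto $\Sigma$.
So there is a vector space complement $M_*$ to $JM$ on which this component vanishes. Let $\chi$ agree
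with $\varphi$ on $M_*\times Z$, and put $\varphi'=\varphi-\chi$ and $a'=a-\hat\chi$. Then $\varphi'$
vanishes on $M_*\times Z$ and on $M\times U$. Hence $a'$ vanishes on any triple in which at most one
element has a non-zero $\Sigma$-component at $0$. Also $Na'$ vanishes on $(JM)^3$. For $r,m,m'$ as in
Lemma~\ref{lem_local}, we conclude that
\begin{equation}\label{eq_zero}
a'(r,m,m')=Na'(r,m,m')=0.
\end{equation}

The space of $r\in JM$ with $r(0)\in W_1$ is spanned by elements of size at most $20$. Indeed, take an
element of size at most $4$ and subtract multiples of at most four $\sigma$-elements. For such $r$,
equation (\ref{eq_zero}) says that $\varphi'(r,\br\sigma{\sigma'})=0$, so $\varphi'(r,Z)=0$. It follows
that $a'$ depends only on the $\Sigma$-components of the values of its arguments at $0$. Applying
(\ref{eq_zero}) to a $\sigma''$-element $r$, we get $a'=0$.

\textit{Step 5: the bilinear part vanishes.} By Step~2 and Lemma~\ref{lem_D}(a), it has the form
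$\ev^*(\zeta\br\cdot\cdot+b)$ with $b\in(W_L\oplus W_0)^*\otimes V^*$. The norm of its symmetrization
is also top. Evaluate this norm on $m,m'$ from Lemma~\ref{lem_local}, with $\sigma\in W_L\oplus W_0$ and
$\sigma'\in V$. We get $b(\sigma,\sigma')=0$, so $b=0$. Then $\zeta=0$ by Lemma~\ref{lem_H2}.
\end{proof}

\section{\large Proof of Theorem~\ref{thm_main} and Corollaries}

Let $\Gamma\to P$ be an epimorphism of finite $p$-groups such that $H^2(Q,\Gamma)=H^2(Q,P)=Z^*$, and let
$K$ be the kernel of $\Gamma\to Q$. Then $K/[K,\Gamma]K^p=Z$, and the commutator in $\Gamma$ induces the
bracket $\br\cdot\cdot$. Let $\Delta\leq\Gamma^X$ be the preimage of $M$, so that
$\Gamma^+=\Delta\rtimes V$. Put $\Delta_x=\Delta/\prod_{y\neq x}K_y$.

The next lemma says that the relations $[K_x,K_y]=1$ contribute nothing to cohomology.

\begin{lem}\label{lem_cross}
Every class in $H^3(P,\Gamma^+)$ is the corestriction of a class in $H^3(M,\Delta)$ inflated from
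$H^3(M,\Delta_0)$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq_sum}
H^3(M,\Delta)=\bigoplus_xH^3(M,\Delta_x).
\end{equation}
By (\ref{eq_rel}) and the K\"unneth formula for $K^X$, the sum is direct, and it consists of the classes
whose components in $H^1(K_x)\otimes H^1(K_y)$ vanish for all $x\neq y$. By symmetry we may take $y=0$.

Let $C\leq\Delta$ consist of the elements with trivial coordinate at $0$, and put
$K'=\prod_{x\neq0}K_x$. The preimage of $\ker\ev$ in $\Delta$ is $C\times K_0$. Restrict a given class to
the pair $(\ker\ev,C\times K_0)$ and take its K\"unneth component in $H^1(C)\otimes H^1(K_0)$. This is a
$\Delta$-invariant bimultiplicative map $t:C\times\bar K\to\F$, where $\bar K=K_0/\Phi(K_0)$. We must
show that $t(K',\bar K)=0$.

Let $\bar K_i$ be the radical series of the $Q$-module $\bar K$, so that $\bar K_0/\bar K_1=Z$. We claim
that
\begin{equation}\label{eq_deep}
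(\lambda-1)\bar K_i\leq\bar K_{i+2}\quad\mbox{for }\lambda\in W_1.
\end{equation}
Since $Q$ is abelian, it suffices to show that $W_1\otimes Z$ vanishes under the action map
$Q\otimes Z\to\bar K_1/\bar K_2$. The group $\Gamma/\Phi(K)$ is metabelian, so this map kills the Jacobi
elements. For $\lambda\in W_1$ and $w\in W$ they give
\[
\lambda\otimes\br{v_j}w\equiv w\otimes\lambda(v_j).
\]
Let $\lambda=x_i\otimes u$. Taking $j\neq i$, we get $\lambda\otimes z\equiv0$ for $z\in U$ and for all
monomials $z\in Z_0$ other than the $\br{v_i}{e_{l,i}}$. For these, with $j\neq i$,
\[
\lambda\otimes\br{v_i}{e_{l,i}}\equiv e_{l,i}\otimes u\equiv(x_j\otimes u)\otimes\br{v_j}{e_{l,i}}\equiv0.
\]
This proves (\ref{eq_deep}).

Next we claim that the functions $x\mapsto\br{m(x)}{m'(x)}$, with $m(0)=0$ and $m'(0)\in W_1$, span
$Z^{X\setminus0}$. Any $m$ with $m(0)\in W_1$ can be made to vanish at $0$ by adding an element of
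$M_1^\circ$. This changes the function by a $U$-valued function, and does not change it if
$m'\in M_1^\circ$. Take $l\leq6$ and $m\in L_l$ with $\pi m=v_l\otimes(\delta_x-\delta_y)$, where
$x,y\neq0$. The constants $m'\in U$ give all $U$-valued functions on $X\setminus0$ with zero sum. The
choice $m'=x_7\otimes u$ and $x-y=v_7$ gives a $U$-valued function with sum $T_lu$. So we get all
$U$-valued functions. Finally, for $x\neq0$, apply Lemma~\ref{lem_local} to an element $r$ of size $4$
with $-x$ in its support, and translate $m,m'$. We obtain a function congruent to
$\br\sigma{\sigma'}\delta_x$ modulo $U$. This proves the claim.

We now show that $t(K',\bar K_i)=0$ by downward induction on $i$. Invariance gives
\[
t([c,g],b)=t(c,b^{g^{-1}}-b)\qquad(c\in C,\ g\in\Delta),
\]
and $[C,\Delta]\leq K'$. Assume that $t(K',\bar K_{i+1})=0$. Then $t(C,\bar K_{i+2})=0$. For
$b\in\bar K_i$, the character $t(\cdot,b)$ of $K'$ vanishes on $[K',\Delta]$, so it factors through
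$Z^{X\setminus0}$. By (\ref{eq_deep}), it vanishes on $[c,g]$ whenever the image $m'\in M$ of $g$ has
$m'(0)\in W_1$. These commutators span $Z^{X\setminus0}$ by the last claim. So $t(K',\bar K_i)=0$, and
(\ref{eq_sum}) follows.

The $V$-module $H^2(M,\Delta)=\bigoplus_xZ^*$ is free, and the lower relative groups vanish. So the
spectral sequence of the quotient $V$ shows that the restriction $H^3(P,\Gamma^+)\to H^3(M,\Delta)$ is
injective. By (\ref{eq_sum}), an invariant class is the norm of its component at $0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We prove the following statements by induction on $j\geq1$.
\begin{enumerate}
\item[(i)] $H^2(Q,G_j)=H^2(Q,P)=Z^*$.
\item[(ii)] The image of $H^3(Q,G_j)\to H^3(Q)$ lies in $\D$.
\item[(iii)] Every class in the kernel of this map vanishes in $H^3(Q,G_{j+1})$.
\end{enumerate}

For $j=1$, statement (i) is clear, and (ii) holds because $\ker\rho^*\leq\D$. A class as in (iii) comes
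from $H^2(P)$. By Lemma~\ref{lem_H2}, it comes from some $\cores\ev^*\zeta$. Since $\zeta$ vanishes in
$H^2(P)$, the class $\ev^*\zeta$ vanishes on the preimage of $M$ in $G_2$. Hence $\cores\ev^*\zeta$
vanishes in $H^2(G_2)$, which gives (iii).

Assume the statements for $\Gamma=G_j$, and consider the triple $\Gamma^+\to P\to Q$. A class in
$H^2(Q,\Gamma^+)$ maps to $H^2(P,\Gamma^+)=(\bigoplus_xZ^*)^V$. Let $\zeta$ be the component of its image
at $0$. The corresponding class $N\ev^*\zeta$ in $H^2(M)$ is top, so $\zeta=0$ by Lemma~\ref{lem_H2}.
Thus the class comes from $H^2(Q,P)$, which proves (i).

Let $\xi\in H^3(Q,\Gamma^+)$ have images $c\in H^3(Q)$ and $\xi'\in H^3(P,\Gamma^+)$. By
Lemma~\ref{lem_cross}, $\xi'=\cores\xi_0$ with $\xi_0\in H^3(M,\Delta_0)$. A linear section of $\ev$ gives
$M=Q\times\ker\ev$ and $\Delta_0=\Gamma\times\ker\ev$. Therefore
\[
\xi_0=\xi_1+\xi_2\in H^3(Q,\Gamma)\oplus\bigl(Z^*\otimes(\ker\ev)^*\bigr).
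\]
The image of $\xi_0$ in $H^3(M)$ is $\tilde c=\ev^*c_1+\hat\varphi$. Here $c_1\in\D$ is the image of
$\xi_1$, and $\hat\varphi$ is the image of $\xi_2$. We have $\rho^*c=\cores\tilde c$, so $N\tilde c$ is top.
By Proposition~\ref{prop_norm}, $\tilde c=\hat\chi$. Hence $c\in\D$, which proves (ii).

Suppose that $c=0$. Then $N\hat\chi=0$, so $\chi=0$ by Lemma~\ref{lem_chi}, and $\tilde c=0$. By the
K\"unneth formula for $M$, we get $c_1=0$ and $\xi_2=0$. By induction, $\xi_1$ vanishes in
$H^3(Q,G_{j+1})$. By naturality, $\xi'$ vanishes in $H^3(P,G_{j+2})$. So the image of $\xi$ in
$H^3(Q,G_{j+2})$ comes from a class in $H^3(Q,P)$ with zero image in $H^3(Q)$. That class vanishes
already in $H^3(Q,G_2)$. This proves (iii) and completes the induction.

Since $Z^*$ embeds in $H^2(Q)$, statement (i) gives $H^1(G)=H^1(Q)$. Thus the kernel $K$ of $G\to Q$ is
$\Phi(G)$. By (iii), every class in $H^2(G_j)$ becomes inflated from $Q$ in $H^2(G_{j+1})$. Passing to the
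limit, we get
\[
H^2(G)=H^2(Q)/Z^*.
\]
So $G$ has a pro-$p$ presentation with $d=\dim Q$ generators and $d(d+1)/2-\dim Z$ relations.

By Lemma~\ref{lem_faithful}, $G$ is a closed self-similar group of automorphisms of $X^*$, regular branch
over $K$. The open subgroup $K$ contains some $\st_G(D)$, so $G$ is regular branch over $\st_G(D)$ as
well. A closed self-similar group which is regular branch over a level stabilizer is of finite type
\cite[Theorem~3]{sunic}.

It remains to show that $G$ is just-infinite. Every non-trivial normal subgroup of a level-transitive
group contains the commutator subgroup of some $\rs_G(j)$ \cite[proof of Theorem~4]{justinf}. So it
suffices to show that the finitely generated pro-$p$ group $K$ has no non-zero homomorphism to $\Z_p$.

Suppose it has one. On every level there is a vertex $v$ such that this homomorphism is non-zero on the
copy $K_v$ of $K$ below $v$. Let $E(v)$ be the group of sections at $v$ of the stabilizer of $v$ in $K$.
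Then $K\leq E(v)\leq G$, and we have a non-zero $E(v)$-invariant homomorphism $K\to\Z_p$. Its transfer is
a non-zero homomorphism $E(v)\to\Z_p$. There are only finitely many groups between $K$ and $G$. So there
are a group $E$ and a non-zero homomorphism $f:E\to\Z_p$ such that $E=E(v)$ for vertices $v$ of
arbitrarily large level.

Choose $s$ with $f(K)\not\leq p^s\Z_p$. Compose $f$ with the section map at $v$, and transfer from the
stabilizer of $v$ to $K$. The resulting homomorphism agrees with $f$ on $K_v$. Reducing modulo $p^s$, we
get homomorphisms $K\to\Z/p^s$ which are non-trivial on $K^{X^j}$ for arbitrarily large $j$. But there
are only finitely many such homomorphisms, and each has an open kernel. This is a contradiction.
\end{proof}

For the Grigorchuk group, the quotient by the $j$-th level stabilizer needs $2j+1$ relations when
$j\geq3$ \cite{benli}. Our groups behave differently.

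\begin{cor}
The finite $p$-groups $G/\st_G(j)$ have pro-$p$ presentations with numbers of generators and relations
bounded independently of $j$.
\end{cor}

\begin{proof}
With $D$ as above, $\st_G(D+j)=\st_G(D)^{X^j}$. By transitivity, this subgroup is normally generated by a
finite generating set of $\st_G(D)$ placed at one vertex. Add these elements to the relations of $G$.
\end{proof}

\begin{cor}
For every odd prime $p$, the iterated wreath product $\ldots\wr C_p\wr C_p$ contains a closed finitely
presented branch subgroup of positive Hausdorff dimension.
\end{cor}

\begin{proof}
Write every letter of $X=\F^n$ as $n$ letters of $\F$. Then $G$ acts on the $p$-regular tree with cyclic
vertex permutations, and it is a branch group there. The dimension is positive because
$\st_G(D+j)/\st_G(D+j+1)$ has order at least $p^{|X|^j}$.
\end{proof}

\begin{rem}
The proof uses that $p$ is odd, and the case $p=2$ is not settled here. We have not tried to make $n$
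small. Theorem~\ref{thm_main} concerns pro-$p$ presentations and makes no claim about abstract
presentations of dense subgroups of $G$.
\end{rem}

\end{document}
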